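\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}
\title{\bf One-dimensional symmetry away from stagnation\\ for semilinear elliptic equations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Entire solutions of $\Delta u=f(u)$ are studied in any dimension $N\ge2$, for an arbitrary continuous function $f$. We prove that a solution is one-dimensional if the norm of its gradient lies between two positive constants. This was known in the plane, where it is the Liouville theorem of Hamel and Nadirashvili for the steady Euler equations. No monotonicity or stability is assumed. More generally, a solution with bounded gradient either obeys Modica's inequality or is one-dimensional. We also show that the unbounded solutions of the elliptic sine-Gordon equation with growth of order less than two are one-dimensional. The proofs combine the behavior of $u$ along its gradient lines, the Harnack inequality and a blow-up argument.
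\end{abstract}

\section{Introduction and main results}\label{intro}

This paper deals with the solutions $u\in C^2(\R^N)$ of
\begin{equation}\label{eq}
\Delta u=f(u)\quad\hbox{in }\R^N,
\end{equation}
where $N\ge2$. The function $f$ is continuous on an interval containing the range of $u$, and $F$ denotes a primitive of $f$. We call $u$ one-dimensional if $u(x)=h(x\cdot e)$ for some function $h$ and some unit vector $e$. Our main hypothesis is that the potential flow $\nabla u$ is bounded and away from stagnation:
\begin{equation}\label{hyp}
0<\inf_{\R^N}|\nabla u|\le\sup_{\R^N}|\nabla u|<+\infty.
\end{equation}
For $N=2$, the solutions of~\eqref{eq} are stream functions of steady ideal flows, and Hamel and Nadirashvili~\cite{HN} proved that such flows are parallel under~\eqref{hyp}. The problem considered here is whether~\eqref{eq}-\eqref{hyp} force one-dimensional symmetry when $N\ge3$. It is the counterpart of De Giorgi's problem in which monotonicity is replaced with~\eqref{hyp}. To our knowledge it was open in every dimension $N\ge3$, although we do not know of a place where it is recorded as a conjecture.

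\subsubsection*{Main results}

The answer is positive and, unlike in De Giorgi's problem, there is no critical dimension.

\begin{theorem}\label{th1}
Every solution of~\eqref{eq} satisfying~\eqref{hyp} is one-dimensional.
\end{theorem}

There is a version for vector fields in which no nonlinearity is given in advance.

\begin{theorem}\label{th2}
Let $v=\nabla u\in C^2(\R^N,\R^N)$ satisfy~\eqref{hyp}, and assume that $\Delta v(x)$ is a multiple of $v(x)$ for each $x\in\R^N$. Then $v(x)=V(x\cdot e)\,e$ for some positive function $V$ and some unit vector $e$.
\end{theorem}

If $N=2$ and $v$ is obtained by rotating a steady Euler flow through a right angle, the assumption on $\Delta v$ expresses the transport of the vorticity. The planar case of Theorem~\ref{th2} is therefore the theorem of~\cite{HN}.

Both statements will be derived from the following alternative, in which $u$ may be unbounded and may have critical points.

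\begin{theorem}\label{th3}
Let $u$ solve~\eqref{eq}, with $\sup_{\R^N}|\nabla u|<+\infty$ and $m:=\inf_{\R^N}F(u)>-\infty$. Then either
\begin{equation}\label{modica}
|\nabla u|^2\le2\,(F(u)-m)\quad\hbox{in }\R^N,
\end{equation}
or $u$ is one-dimensional and $|\nabla u|^2-2\,(F(u)-m)$ is a positive constant.
\end{theorem}

For bounded solutions and smooth $f$,~\eqref{modica} is Modica's inequality~\cite{Mo}, see also~\cite{CGS,FV}. Theorem~\ref{th3} identifies all Lipschitz-continuous solutions for which it fails. When $F$ is bounded, the bound on the gradient can itself be deduced from a growth condition.

\begin{theorem}\label{th4}
Assume that $F$ is bounded on $\R$, and let $u$ solve~\eqref{eq} with $u(x)=O(|x|^\gamma)$ as $|x|\to+\infty$, for some $\gamma<2$. Then $\nabla u$ is bounded, so that Theorem~$\ref{th3}$ applies. If in addition $F$ is periodic and $f$ is Lipschitz-continuous, then $u$ is bounded or one-dimensional.
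\end{theorem}

For instance, the only unbounded solutions of $\Delta u=\sin u$ with such a growth are the rotating motions of the pendulum, viewed as functions of $x\cdot e$. As a second example, let $f\ge0$ be supported in $[0,1]$, as in combustion models. Then every solution with such a growth which takes a negative value is one-dimensional. Indeed,~\eqref{modica} would give $\nabla u=0$ in $\{u<0\}$, and $u$ would be constant.

\subsubsection*{Counter-examples when the assumptions are relaxed}

The upper bound in~\eqref{hyp} is needed. The function $x_2\cosh x_1$ from~\cite{HN} solves $\Delta u=u$, and the function $x_1x_2+x_3$ from~\cite{HK} is harmonic. Both satisfy $|\nabla u|\ge1$.

The lower bound cannot be replaced with $|\nabla u|>0$. De Regibus and Ruiz~\cite{DR} constructed a bounded planar solution without critical points which is not one-dimensional, and one can add dummy variables to it. For $N\ge9$, the monotone solutions of the Allen-Cahn equation found in~\cite{DKW} are further examples.

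In Theorem~\ref{th2} the field has to be a gradient, as is shown by $v=(\cos x_3,\sin x_3,0)$, for which $|v|=1$ and $\Delta v=-v$. Theorem~\ref{th4} fails for $\gamma=2$, with $f=0$ and $u=x_1x_2$. Its last alternative cannot be dropped either: the bounded function $4\arctan\big(\cosh(x_1/\sqrt2)/\cosh(x_2/\sqrt2)\big)$ solves $\Delta u=\sin u$.

\subsubsection*{Comments on related rigidity results}

Hamel and Karakhanyan~\cite{HK} proved a rigidity theorem away from stagnation which holds in all dimensions. It concerns the case $f=0$ in a cylinder with bounded section and Neumann conditions, and needs no upper bound on the gradient. For nonlinear equations, the earlier results we know of under a non-stagnation condition alone are planar. Farina~\cite{Fa} treated solutions without critical points under a growth condition on the angle of $\nabla u$, and a logarithmic bound for this angle is the main estimate of~\cite{HN}. Planar flows were classified through their sets of directions in~\cite{GXX}. A new proof of the theorem of~\cite{HN}, valid for $H^1_{loc}$ flows, is given in~\cite{GLXX}. See~\cite{GWXY,Ti} for other recent results in the strip and in the plane.

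De Giorgi's conjecture is about bounded monotone solutions. The classical results are~\cite{GG} for $N=2$,~\cite{AC} for $N=3$, and~\cite{Sa} for $N\le8$ under a condition on the limits. The method of~\cite{AC,GG} needs stability and an essentially quadratic growth of $\int_{B_R}|\nabla u|^2$. Under~\eqref{hyp}, stability is not known beforehand and this integral is of order $R^N$. Symmetry results in all dimensions include those for bounded monotone solutions with Lipschitz level sets~\cite{BBG}, and for bounded solutions with equality at one point in Modica's inequality~\cite{CGS}.

Theorem~\ref{th3} is a semilinear analogue of a theorem of De Silva and Savin~\cite{DS}, according to which the global Lipschitz solutions of a class of two-phase free boundary problems are one-phase or two-plane solutions. Theorem~\ref{th4} may be compared with the Liouville theorem of Moser and Struwe~\cite{MS}, on solutions with linear growth of periodic variational problems whose integrand does not depend on $u$. Lemma~\ref{lemgrad} below is a gradient bound of the type obtained by Caffarelli~\cite{Ca} for combustion nonlinearities, here for all $f$ with bounded primitive.

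\subsubsection*{Strategy of the proofs and plan of the paper}

We follow the scheme of~\cite{HK}. There, the streamlines show that the potential tends to both infinities, a comparison with one-dimensional solutions gives a one-sided bound, and the Harnack inequality turns this bound into a description of the solution at infinity. In our setting, the one-sided bound concerns Modica's function $P=|\nabla u|^2-2F(u)$. It is obtained in Section~\ref{sec2} from the streamlines and from the sliding of almost one-dimensional barriers, in the manner of~\cite{BCN}. In Section~\ref{sec3}, the weak Harnack inequality shows that $P$ and the direction of $\nabla u$ are almost constant on average in large balls. This use of a bounded subsolution comes from the theory of harmonic maps~\cite{GH,HJW}, and a related argument appears in~\cite{DS}.

As there is no bounded section, the maximum principle used at the end of~\cite{HK} is not available. Instead, we show in Section~\ref{sec4} that the information propagates from large balls to small ones. The argument is a blow-up in the spirit of~\cite{Ev}, with two differences. It is done in $L^1$, by means of a test function of Boccardo and Gallou\"et~\cite{BG}. Moreover, we pass to the limit in first-order conservation laws, which are insensitive to a concentration of the curvature of the level sets. All constants are independent of $f$. The theorems are proved in Sections~\ref{sec5} and~\ref{sec6}.

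Throughout, $B_r$ is the open ball of center $0$ and radius $r$,  $u_i=\partial_iu$, and $x'=(x_1,\dots,x_{N-1})$. The operators $\nabla'$ and $\Delta'$ act on $x'$.

\section{Streamlines and bounds on the primitive}\label{sec2}

The first lemma adapts the streamline argument of~\cite[Section~2]{HK}. In the plane, the connectedness of the level sets was proved in~\cite{HN}.

\begin{lemma}\label{lemflow}
If $u\in C^2(\R^N)$ and $\inf_{\R^N}|\nabla u|>0$, then $u$ takes every real value on each streamline of $\nabla u$, and all level sets of $u$ are connected.
\end{lemma}

\begin{proof}
The field $\nabla u/|\nabla u|^2$ is bounded and of class $C^1$. Its flow $\xi_s(x)$ is thus defined and continuous on $\R\times\R^N$, and $u(\xi_s(x))=u(x)+s$. The level set $\{u=t\}$ is the image of $\R^N$ under the continuous map $x\mapsto\xi_{t-u(x)}(x)$.
\end{proof}

The next lemma converts this into a bound on $F$.

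\begin{lemma}\label{lemF}
Let $u$ solve~\eqref{eq}, with $|\nabla u|\le M$ and $u(\R^N)=\R$. Then $\osc_\R F\le M^2/2$.
\end{lemma}

\begin{proof}
Assume that $2(F(t)-F(T))>M^2$ for some $t$ and $T$. After possibly replacing $u$ with $-u$ and $F$ with $F(-\,\cdot)$, we have $t<T$. Set $G(s):=F(s)+2\varepsilon s$, with $\varepsilon>0$ so small that $2(G(t)-G(T))>M^2$. By Sard's theorem, $G$ has a regular value $g\in(G(T),G(t)-M^2/2)$. Let $t_1$ be the first point of $(t,T)$ at which $G=g$. Then $G>g$ in $[t,t_1)$ and $G'(t_1)<0$. In particular $f(t_1)<0$, and
$$d:=\int_t^{t_1}\frac{ds}{\sqrt{2(G(s)-g)}}<+\infty.$$
Let $h$ be the inverse of $s\mapsto\int_s^{t_1}(2(G-g))^{-1/2}$, extended evenly to $[-d,d]$. It is of class $C^2$, and
$$h''=f(h)+2\varepsilon,\quad h\le h(0)=t_1,\quad h'(d)=-\sqrt{2(G(t)-g)}<-M.$$
Fix $R>0$ with $(N-1)\max|h'|\le\varepsilon R$, and put $\psi(x):=h((|x|-R)^+)$ for $|x|\le R+d$.

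The continuous function $y\mapsto\min_{|x|\le R+d}(u(x+y)-\psi(x))$ is positive if $u(y)>t_1+M(R+d)$ and negative if $u(y)=t$. Hence it vanishes somewhere. After a translation, $u\ge\psi$ in $\overline{B_{R+d}}$ with equality at a point $x_0$.

If $|x_0|<R$, then $u$ has a local minimum at $x_0$, whereas $\Delta u(x_0)=f(t_1)<0$. If $R\le|x_0|<R+d$, then the function $h(|x|-R)$ is of class $C^2$ near $x_0$ and touches $u$ from below at $x_0$. This gives $\Delta u(x_0)\ge f(u(x_0))+\varepsilon$. Lastly, if $|x_0|=R+d$, then $|\nabla u(x_0)|\ge|h'(d)|>M$. All three cases are impossible.
\end{proof}

\section{The Harnack inequality and the behavior at infinity}\label{sec3}

We say that $u\in C^2(B_1)$ is \emph{admissible} if, for some function $F$ of class $C^1$,
$$\Delta u=F'(u),\qquad|\nabla u|\le1,\qquad F(u)\ge0\qquad\hbox{in }B_1.$$
We then write
$$\rho:=|\nabla u|,\qquad\nu:=\nabla u/\rho,\qquad P:=\rho^2-2F(u),$$
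with $\nu:=0$ where $\rho=0$. The function $P$ is of class $C^1$ and $P\le\rho^2\le1$. If $u$ is replaced with $u(r\,\cdot)/r$ and $F$ with $F(r\,\cdot)$, the equation is preserved and $(\rho,\nu,P)$ becomes $(\rho,\nu,P)(r\,\cdot)$.

The following identities are of a classical type, see for instance~\cite{CGS,Ev,Fa,GXX}. We check that they need no derivative of $f$.

\begin{lemma}\label{lemid}
Let $u$ be admissible and set $X:=(\nu\cdot\nabla)\nu-(\dv\nu)\,\nu$ in $\{\rho>0\}$. In this set, $|X|^2\le N|D\nu|^2$ and, in the sense of distributions,
\begin{equation}\label{id1}
\nabla P=2\rho^2X,\qquad\dv X=|D\nu|^2-|X|^2,
\end{equation}
\begin{equation}\label{id2}
\dv(\rho^2\nabla\nu_i)=-\rho^2|D\nu|^2\nu_i\qquad(1\le i\le N).
\end{equation}
Furthermore, in the whole of $B_1$,
\begin{equation}\label{id3}
\sum_{i<N}\partial_i(2u_Nu_i)+\partial_N\big(P-2|\nabla'u|^2\big)=0.
\end{equation}
\end{lemma}

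\begin{proof}
We have $\nabla P=2(D^2u\,\nabla u-\Delta u\,\nabla u)$. This gives~\eqref{id3} and the first identity in~\eqref{id1}.

Let $\Pi:=I-\nu\otimes\nu$, $A:=\Pi\,D^2u\,\Pi/\rho$ and $k:=(\nu\cdot\nabla)\nu$. Then $D\nu=A+k\otimes\nu$, where $A$ is symmetric, $A\nu=0$ and $k\cdot\nu=0$. Therefore
\begin{equation}\label{Ak}
|D\nu|^2=|A|^2+|k|^2,\qquad|X|^2=(\tr A)^2+|k|^2,\qquad\tr\big((D\nu)^2\big)=|A|^2.
\end{equation}
The identity $\dv X=\tr((D\nu)^2)-(\dv\nu)^2$ holds for every smooth field $\nu$, hence for every $C^1$ field by mollification. Together with~\eqref{Ak}, it gives the second identity in~\eqref{id1}. The bound on $|X|$ also follows from~\eqref{Ak}.

Finally, set $\Omega_{ij}:=u_j\nabla u_i-u_i\nabla u_j=\rho^2(\nu_j\nabla\nu_i-\nu_i\nabla\nu_j)$. By mollification again,
$$\dv\Omega_{ij}=\partial_i(u_j\Delta u)-\partial_j(u_i\Delta u)=\partial_i\partial_j(F(u))-\partial_j\partial_i(F(u))=0.$$
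Taking the divergence of $\rho^2\nabla\nu_i=\sum_j\nu_j\Omega_{ij}$ yields~\eqref{id2}.
\end{proof}

We shall use the estimates of De Giorgi, Nash and Moser, see~\cite[Chapter~8]{GT} and~\cite[Chapter~4]{HL}. Let $L=\dv(\mathcal A\nabla\,\cdot)$, where $\mathcal A$ is a measurable symmetric matrix with eigenvalues in $[\lambda,1/\lambda]$. Let $0<r<R$ and $w\in H^1_{loc}(B_R)$. With constants $C$ and $\gamma_0>0$ depending only on $N$, $\lambda$ and $r/R$:
\begin{itemize}
\item[(E1)] if $Lw\ge0$, then $\sup_{B_r}w\le C\fint_{B_R}w^+$;
\item[(E2)] if $Lw\le0$ and $w\ge0$, then $\fint_{B_r}w\le C\inf_{B_r}w$;
\item[(E3)] if $Lw=0$, then $\sup_{B_r}|w|+R^{\gamma_0}[w]_{C^{0,\gamma_0}(B_r)}\le C\fint_{B_R}|w|$.
\end{itemize}

In this section and the next, $\delta\in(0,1/5]$ is a parameter, and the positive constants $c$ and $C$ depend only on $N$ and $\delta$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ in $(-\infty,2\delta]$ and to $1$ in $[3\delta,+\infty)$, and we set
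$$W:=\big((P-\delta)^+\big)^2,\qquad b:=\max(\rho^2,\delta),\qquad L:=\dv(b^{-1}\nabla\,\cdot).$$
The operator $L$ is uniformly elliptic, since $\delta\le b\le1$.

\begin{lemma}\label{lemen}
If $u$ is admissible, then $LW\ge4(P-\delta)^+|D\nu|^2$ in $B_1$ and, for every $w_0\in\R$,
\begin{equation}\label{energy}
\int_{B_{1/2}\cap\{P>2\delta\}}\big(|D\nu|^2+|\nabla P|^2\big)\le C\int_{B_1}|W-w_0|.
\end{equation}
\end{lemma}

\begin{proof}
In $\{P\ge\delta\}$ we have $\rho^2\ge\delta$. Hence $b^{-1}\nabla W=4(P-\delta)^+X$, and~\eqref{id1} gives
\begin{equation}\label{divPX}
\dv\big((P-\delta)^+X\big)=(P-\delta)^+|D\nu|^2+\mathbf 1_{\{P>\delta\}}\,(2\rho^2-P+\delta)\,|X|^2\quad\hbox{in }B_1.
\end{equation}
The first assertion follows, as $P\le\rho^2$.

Let $s:=\int_{B_1}|W-w_0|$. By (E1), the function $Z:=w_0+Cs-W$ is nonnegative in $B_{3/4}$ for a suitable $C$, and its integral is bounded by a multiple of $s$. Let $\zeta\in H^1_0(B_{3/4})$ solve $-L\zeta=1$. Then $0\le\zeta\le C$ by~\cite[Theorem~8.16]{GT}. Testing this equation with a fixed bump function shows that $\int\zeta=\int b^{-1}|\nabla\zeta|^2\ge c$. Since $\zeta\le C$, at least half of this integral comes from a ball $B_r$, with $r\in(1/2,3/4)$ depending only on $N$ and $\delta$. Thus $\zeta\ge c$ in $B_{1/2}$ by (E2). Testing the inequality for $W$ with $\zeta^2$, we get
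\begin{align*}
4\int(P-\delta)^+|D\nu|^2\zeta^2&\le\int b^{-1}\nabla Z\cdot\nabla(\zeta^2)\\
&=2\int b^{-1}\nabla\zeta\cdot\nabla(\zeta Z)-2\int b^{-1}Z|\nabla\zeta|^2\le2\int\zeta Z\le Cs.
\end{align*}
This proves~\eqref{energy}, because $|\nabla P|\le2\sqrt N|D\nu|$.
\end{proof}

For $\ell\in\R$ and a unit vector $e$, define the excess
$$E(r,\ell,e):=\fint_{B_r}\big|(P-\ell,\,\nu-e)\big|.$$
When Modica's inequality fails, the excess is small in large balls.

\begin{lemma}\label{leminf}
Let $u$ solve~\eqref{eq}, with $|\nabla u|\le1$, $\inf_{\R^N}F(u)=0$ and $\sup_{\R^N}P=5\delta>0$. Then $F(u)\le1/2$ in $\R^N$, and $\min_{|e|=1}E(R,5\delta,e)\to0$ as $R\to+\infty$.
\end{lemma}

\begin{proof}
The function $16\delta^2-W$ is a nonnegative supersolution of $L$ in $\R^N$, with infimum $0$. By (E2), its average over $B_R$ tends to $0$ as $R\to+\infty$. Denote by a subscript $R$ the composition with $x\mapsto Rx$. Then $P_R\to5\delta$ in measure in $B_1$, and~\eqref{energy} with $w_0=16\delta^2$ gives $\nabla(\chi(P_R)\nu_R)\to0$ in $L^2(B_{1/2})$. As $|\chi(P_R)\nu_R|\to1$ in measure, the Poincar\'e inequality provides unit vectors $e_R$ such that
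\begin{equation}\label{meas}
(P_R-5\delta,\,\nu_R-e_R)\to0\quad\hbox{in measure in }B_{1/2}.
\end{equation}

Along some sequence, $e_R\to e$ and the functions $(u(R\,\cdot)-u(0))/R$ converge uniformly in $B_{1/2}$ to a function $U$ with $U(0)=0$. Their derivatives $\rho_R\,\nu_R\cdot e$ in the direction $e$ are bounded. By~\eqref{meas} and $\rho^2\ge P$, they exceed $\sqrt\delta$ outside sets whose measure tends to $0$. Hence $e\cdot\nabla U\ge\sqrt\delta$, and $U(-e/4)<0<U(e/4)$. It follows that $u(\R^N)=\R$. Lemma~\ref{lemF} now gives $F\le1/2$, so that $|P|\le1$. Then~\eqref{meas} implies that $E(R/2,5\delta,e_R)\to0$.
\end{proof}

\section{Decay of the excess}\label{sec4}

In this section we work under the assumptions
\begin{equation}\label{small}
u\hbox{ is admissible},\quad F(u)\le\tfrac12,\quad4\delta\le\ell\le6\delta,\quad E(1,\ell,e)\le\sigma,\quad0<\sigma\le1.
\end{equation}
We put $Y:=(P-\ell,\nu-e)$, which is bounded by an absolute constant, and $\kappa:=2/(N+2)$. The first lemma shows that $Y/\sigma$ is compact in $L^1$ as $\sigma\to0$, and that the terms which are quadratic in $Y$ are negligible.

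\begin{lemma}\label{lemcomp}
Under~\eqref{small},
\begin{equation}\label{quad}
\big|B_{1/2}\cap\{P<3\delta\}\big|+\int_{B_{1/2}}|Y|^2\le C\sigma^{1+\kappa}
\end{equation}
and
\begin{equation}\label{w11}
\int_{B_{1/4}}\big|\nabla(\chi(P)Y)\big|\le C\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Since $|W-(\ell-\delta)^2|\le2|P-\ell|$, estimate~\eqref{energy} gives
\begin{equation}\label{en2}
\int_{B_{1/2}\cap\{P>2\delta\}}|\nabla Y|^2\le C\sigma.
\end{equation}
The bounded functions $g_0:=\max(P,2\delta)-\ell$ and $g_1:=\chi(P)(\nu-e)$ thus satisfy $\|g_j\|_{L^1}+\|g_j\|^2_{H^1}\le C\sigma$ in $B_{1/2}$. By the Gagliardo-Nirenberg inequality in this ball,
$$\|g_j\|_{L^2}^2\le C\,\|g_j\|_{H^1}^{2N/(N+2)}\,\|g_j\|_{L^1}^{4/(N+2)}\le C\sigma^{1+\kappa}.$$
Now $Y=(g_0,g_1)$ in $\{P\ge3\delta\}$, while $|g_0|\ge\delta$ in $\{P<3\delta\}$. This proves~\eqref{quad}.

To prove~\eqref{w11}, let $z$ be a component of $Y/\sigma$. By~\eqref{id1}-\eqref{id2}, there is $a\in\{\rho^2,\rho^{-2}\}$ such that
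\begin{equation}\label{eqz}
|\dv(a\nabla z)|\le C\sigma^{-1}|D\nu|^2\quad\hbox{in }\{\rho>0\},
\end{equation}
and $c\le a\le C$ in $\{P\ge2\delta\}$. Let $\eta\in C^\infty_c(B_{1/2},[0,1])$ be equal to $1$ in $B_{1/4}$. We write $\chi$ for $\chi(P)$ and set
$$\tau:=\frac1{2N}\le\kappa,\qquad\omega:=(1+|z|)^{1+\tau},\qquad y:=\chi z,\qquad J:=\int\eta^3\chi\,|\nabla z|<+\infty.$$
The function $\Psi(s):=\int_0^s(1+|t|)^{-1-\tau}dt$ is bounded. Test~\eqref{eqz} with $\eta^4\chi^2\Psi(z)$. The source term and the term containing $\nabla\chi$ are bounded by a constant, owing to~\eqref{en2}. The term containing $\nabla\eta$ is at most $CJ$. Hence
\begin{equation}\label{bg}
\int\eta^4\chi^2\,\frac{|\nabla z|^2}{\omega}\le C(1+J).
\end{equation}

Next, $\nabla\chi$ vanishes outside $\{2\delta<P<3\delta\}$ and $|z|\le C/\sigma$. From~\eqref{quad},~\eqref{en2} and the Cauchy-Schwarz inequality, $\int_{B_{1/2}}|z\nabla\chi|\le C\sigma^{\kappa/2}\le C$. As $\|y\|_{L^1(B_1)}\le C$, the Sobolev inequality yields
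\begin{equation}\label{sob}
\|\eta^3y\|_{L^{N/(N-1)}}\le C\,\|\nabla(\eta^3y)\|_{L^1}\le C(1+J).
\end{equation}
In $\{P\ge3\delta\}$ we have $z=y$. The integral of $\omega$ over $B_{1/2}\cap\{P<3\delta\}$ is at most $C\sigma^{\kappa-\tau}\le C$. Using $1+\tau=1-(N-1)\tau+1/2$ and H\"older's inequality, we obtain
\begin{align*}
\int\eta^2\omega&\le C+C\int|y|^{1-(N-1)\tau}\,|\eta^3y|^{1/2}\\
&\le C+C\,\|y\|_{L^1}^{1-(N-1)\tau}\,\|\eta^3y\|_{L^{N/(N-1)}}^{1/2}\le C(1+J)^{1/2}.
\end{align*}
With~\eqref{bg} and the Cauchy-Schwarz inequality, this gives $J^2\le C(1+J)^{3/2}$. Thus $J\le C$, and~\eqref{w11} follows from~\eqref{sob}.
\end{proof}

The limits of $Y/\sigma$ will solve a linear system with layered coefficients. Its regularity is of the same nature as that of the laminates in~\cite{CKV}. Let $r_0:=1/(4\sqrt N)$ and $Q:=(-r_0,r_0)^N\subset B_{1/4}$.

\begin{lemma}\label{lemlin}
Let $\alpha$ and $\beta$ be measurable functions of $x_N$, with values in $[\delta,1/\delta]$. Assume that $\Lambda=(q,z_1,\dots,z_{N-1})\in L^1(Q,\R^N)$ satisfies, in the sense of distributions,
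\begin{equation}\label{lin}
\partial_Nq=-2\sum_{j<N}\partial_j(\alpha z_j),\qquad\partial_Nz_i=\tfrac12\,\partial_i(\beta q),\qquad\partial_jz_i=\partial_iz_j\qquad(i,j<N).
\end{equation}
Then $\|\Lambda\|_{C^{0,\gamma_0}(B_{r_0/4})}\le C\|\Lambda\|_{L^1(Q)}$, with $\gamma_0>0$ depending only on $N$ and $\delta$.
\end{lemma}

\begin{proof}
The system is preserved by mollification in $x'$. It is thus enough to prove the estimate for the mollified functions, defined in a slightly smaller box. All their $x'$-derivatives lie in $L^1(dx_N;L^\infty(dx'))$. By~\eqref{lin}, so do the $x_N$-derivatives of these, and hence all $x'$-derivatives are bounded. Using~\eqref{lin} once more, we see that $\Lambda$ is Lipschitz-continuous and that
$$\beta\,\Delta'q+\partial_N(\alpha^{-1}\partial_Nq)=0,\qquad\alpha\,\Delta'z_i+\partial_N(\beta^{-1}\partial_Nz_i)=0.$$
These equations are uniformly elliptic and in divergence form, so (E3) applies.
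\end{proof}

We can now carry out the blow-up.

\begin{lemma}\label{lemdecay}
There are $\theta\in(0,1)$, $\sigma_0\in(0,1]$ and $C_0>0$, depending only on $N$ and $\delta$, with the following property. If~\eqref{small} holds with $\sigma\le\sigma_0$, then there are $\ell'\in\R$ and a unit vector $e'$ such that
$$|\ell'-\ell|\le C_0\sigma\quad\hbox{and}\quad E(\theta,\ell',e')\le\sigma/2.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lemlin}, we can fix $C_0$ and $\theta<r_0/4$ so that every solution of a system~\eqref{lin} with $\|\Lambda\|_{L^1(Q)}\le|B_1|$ satisfies
\begin{equation}\label{choice}
|\Lambda(0)|\le C_0\quad\hbox{and}\quad|\Lambda-\Lambda(0)|\le1/4\ \hbox{ in }B_\theta.
\end{equation}
Assume that no $\sigma_0$ is suitable. There is then a sequence of counter-examples $(u,F,\ell,e,\sigma)$ with $\sigma\to0$. We omit the index and, after rotations, take $e=e_N:=(0,\dots,0,1)$. Write $Y=(p,n)$, with $p=P-\ell$ and $n=\nu-e_N$, and set
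$$a:=2F(u)+\ell\in[4\delta,3],\qquad V:=\nabla u/\sqrt a.$$
Since $\rho^2=a+p$, we have, for $i<N$,
\begin{equation}\label{exp}
\begin{gathered}
n_N=O(|Y|^2),\qquad|\nabla'u|^2=O(|Y|^2),\qquad u_Nu_i=a\,n_i+O(|Y|^2),\\
V_i=n_i+O(|Y|^2),\qquad V_N=1+\frac p{2a}+O(|Y|^2),
\end{gathered}
\end{equation}
with constants depending only on $N$ and $\delta$. Where $|Y|<\delta$, the vector $\nu$ has unit length and these are Taylor expansions. Elsewhere they hold because all terms are bounded.

By~\eqref{quad}, both $|Y|^2/\sigma$ and $(1-\chi(P))Y/\sigma$ tend to $0$ in $L^1(Q)$. By~\eqref{w11}, $\chi(P)Y/\sigma$ is bounded in $W^{1,1}(Q)$. Along a subsequence, therefore,
\begin{equation}\label{conv}
Y/\sigma\to(q,z_1,\dots,z_{N-1},0)=:(\Lambda,0)\quad\hbox{strongly in }L^1(Q),
\end{equation}
and $\|\Lambda\|_{L^1(Q)}\le|B_1|$. We may also assume that $a\rightharpoonup\alpha$ and $1/a\rightharpoonup\beta$ weakly-$*$ in $L^\infty(Q)$. Both limits take their values in $[\delta,1/\delta]$.

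The fields $V$, $aV$ and $V/a$ are gradients, each being $\nabla u$ times a continuous function of $u$. Since $V\to e_N$ in $L^1(Q)$, the limits $\alpha e_N$ and $\beta e_N$ of the last two are curl-free. Hence $\alpha$ and $\beta$ depend on $x_N$ only. By~\eqref{exp}-\eqref{conv}, the gradients $(V-e_N)/\sigma$ converge weakly to $(z_1,\dots,z_{N-1},\beta q/2)$, which gives the last two equations of~\eqref{lin}. The first one follows in the same way from~\eqref{id3}, after replacing $P$ with $p$ and dividing by $\sigma$. Thus $\Lambda$ satisfies~\eqref{choice}.

Let $\ell':=\ell+\sigma q(0)$, and let $e'$ be the unit vector in the direction of $e_N+\sigma(z_1(0),\dots,z_{N-1}(0),0)$. The normalization changes this vector by $O(\sigma^2)$. Then $|\ell'-\ell|\le C_0\sigma$ and
$$\frac{E(\theta,\ell',e')}{\sigma}\to\fint_{B_\theta}|\Lambda-\Lambda(0)|\le\frac14.$$
This contradicts the choice of the sequence.
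\end{proof}

\begin{lemma}\label{lemiter}
Assume~\eqref{small} with $\ell=5\delta$ and $\sigma\le\sigma_1:=\min(\sigma_0,\delta/(2C_0))$. For every integer $j\ge0$, there are $\ell_j\in\R$ and a unit vector $e^j$ such that
$$|\ell_j-5\delta|\le2C_0\sigma\quad\hbox{and}\quad E(\theta^j,\ell_j,e^j)\le2^{-j}\sigma.$$
In particular, $P(0)\ge4\delta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemdecay} successively to the functions $u(\theta^j\,\cdot)/\theta^j$, with $2^{-j}\sigma$ in place of $\sigma$. The increments of $\ell_j$ add up to at most $2C_0\sigma\le\delta$, so that $\ell_j$ stays in $[4\delta,6\delta]$. The last assertion follows from the continuity of $P$, by letting $j\to+\infty$.
\end{proof}

\section{Proof of Theorems~\ref{th1}-\ref{th3}}\label{sec5}

We begin with Theorem~\ref{th3}. Assume that~\eqref{modica} fails at some point. Then $M:=\sup|\nabla u|>0$. Replacing $u$ with $u/M$ and $F$ with $(F(M\,\cdot)-m)/M^2$, we are in the situation of Lemma~\ref{leminf}, with $5\delta:=\sup P\in(0,1]$.

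Fix $r>0$ and let $R_j:=\theta^{-j}r$. By Lemma~\ref{leminf}, the functions $u(R_j\,\cdot)/R_j$ satisfy~\eqref{small} for large $j$, with $\ell=5\delta$ and with numbers $\sigma=s_j\to0$. Lemma~\ref{lemiter}, used at its $j$-th step, provides numbers $\ell_j\to5\delta$ and unit vectors $e^j$ such that, for the function $u$ itself,
$$E(r,\ell_j,e^j)\le2^{-j}s_j\to0.$$
Hence $P=5\delta$ in $B_r$, and $\nu$ is a constant unit vector there. As $r$ is arbitrary, $P$ is a positive constant and $\nabla u$ has a fixed direction in $\R^N$. Theorem~\ref{th3} is proved.

Let now $u$ be as in Theorem~\ref{th1}. By Lemmas~\ref{lemflow} and~\ref{lemF}, $F$ is bounded, so Theorem~\ref{th3} applies. The right-hand side of~\eqref{modica} has infimum $0$, and this inequality is thus incompatible with~\eqref{hyp}. Therefore $u$ is one-dimensional.

Finally, under the assumptions of Theorem~\ref{th2}, the gradient $\Delta v$ of the $C^1$ function $\Delta u$ is normal to the level sets of $u$. These are connected hypersurfaces by Lemma~\ref{lemflow}, so $\Delta u$ is constant on each of them. Thus~\eqref{eq} holds with the continuous function $f(t):=\Delta u(\xi_{t-u(0)}(0))$, and Theorem~\ref{th1} gives the conclusion.\hfill$\Box$

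\begin{remark}
For $N=2$, Section~$\ref{sec4}$ is not needed in the proof of Theorem~$\ref{th1}$. In that case $|A|^2=(\tr A)^2$ in~\eqref{Ak}, and $\dv(\rho^{-2}\nabla P)=0$. The function $P$ is bounded by Section~$\ref{sec2}$, hence constant by {\rm(E3)}, and then $|D\nu|=|X|=0$. For $N\ge3$ the source term $|A|^2-(\tr A)^2$ is minus the scalar curvature of the level sets, and it has no sign.
\end{remark}

\section{Proof of Theorem~\ref{th4}}\label{sec6}

In this section, subscripts $k$ index sequences. We first show that solutions are close to harmonic functions when $F$ is small, however large $f$ may be.

\begin{lemma}\label{lemharm}
Let $u_k$ be admissible, with $u_k(0)=0$ and $\sup_{B_1}F_k(u_k)\to0$. Then a subsequence converges, locally uniformly and in $H^1_{loc}(B_1)$, to a harmonic function $U$. If $U\equiv0$, then $\nabla u_k\to0$ locally uniformly along this subsequence.
\end{lemma}

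\begin{proof}
Choose positive numbers $\varepsilon_k\to0$ with $2F_k(u_k)\le\varepsilon_k$, and omit the index for the moment. Identity~\eqref{divPX} holds with $\varepsilon$ in place of $\delta$. Testing it with $\eta^2$, where $\eta\in C^\infty_c(B_1)$, and using $P\le\rho^2\le1$ and Young's inequality, we find
\begin{equation}\label{cacc}
\int_{\{P>\varepsilon\}}\eta^2\Big((P-\varepsilon)|D\nu|^2+\frac12\rho^2|X|^2\Big)\le2\int|\nabla\eta|^2.
\end{equation}
Let $G:=(\sqrt P-\sqrt\varepsilon)\,\nu$ in $\{P>\varepsilon\}$ and $G:=0$ elsewhere. This field is locally Lipschitz-continuous, and $|G-\nabla u|\le2\sqrt\varepsilon$ because $P\le\rho^2\le P+\varepsilon$. In $\{P>\varepsilon\}$ we have $|\nabla\sqrt P|=\rho^2|X|/\sqrt P\le\sqrt2\,\rho|X|$. By~\eqref{cacc}, the fields $G_k$ are thus bounded in $H^1_{loc}(B_1)$. Along a subsequence, $u_k\to U$ locally uniformly, $G_k\rightharpoonup\nabla U$ in $H^1_{loc}$, and $\nabla u_k\to\nabla U$ in $L^2_{loc}$ and almost everywhere.

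Since $X\cdot\nu=-\dv\nu$, there holds in $\{P>\varepsilon\}$
$$|\dv G|=\Big(\frac{\rho^2-P}{\sqrt P}+\sqrt\varepsilon\Big)\,|\dv\nu|\le2\min\Big(1,\frac{\sqrt\varepsilon}\rho\Big)\,\rho|X|.$$
By~\eqref{cacc}, the Cauchy-Schwarz inequality and dominated convergence, $\mathbf 1_{\{\nabla U\ne0\}}\dv G_k\to0$ in $L^1_{loc}$. Hence $\Delta U=0$ almost everywhere in $\{\nabla U\neq0\}$. The same is true in $\{\nabla U=0\}$, as $\nabla U\in H^1_{loc}$. Therefore $U$ is harmonic.

If $U\equiv0$, then for each $\delta\in(0,1/5]$ the subsolutions $((P_k-\delta)^+)^2$ tend to $0$ in $L^1_{loc}$, hence locally uniformly by (E1). Since $\rho_k^2\le P_k+\varepsilon_k$ and $\delta$ is arbitrary, the last assertion follows.
\end{proof}

\begin{lemma}\label{lemgrad}
There is a constant $C_N$, depending only on $N$, such that every $C^2$ solution of $\Delta u=F'(u)$ in $B_R$ with $0\le F(u)\le K^2$, $K\ge0$, satisfies
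$$|\nabla u(0)|\le C_N\Big(K+\frac1R\osc_{B_R}u\Big).$$
\end{lemma}

\begin{proof}
Otherwise, for each integer $k\ge1$, the inequality fails with $C_N=k$ for some $(u,F,K,R)$. Let $y$ be a maximum point of $(R/2-|x|)\,|\nabla u(x)|$ in $\overline{B_{R/2}}$, and set $M:=|\nabla u(y)|$ and $r:=(R/2-|y|)/2$. Then $M\ge|\nabla u(0)|$, $4Mr\ge R|\nabla u(0)|$, and $|\nabla u|\le2M$ in $y+B_r$. The function
$$u_k(x):=\frac{u(y+rx)-u(y)}{2Mr},\quad\hbox{with }F_k(s):=\frac{F(u(y)+2Mrs)}{4M^2},$$
is admissible. It satisfies $F_k(u_k)\le1/(4k^2)$, $|u_k|\le2/k$ and $|\nabla u_k(0)|=1/2$. This contradicts Lemma~\ref{lemharm}.
\end{proof}

We now prove Theorem~\ref{th4}. We may assume that $\gamma\ge1$ and $F\ge0$. Let $S(R):=\max_{\overline{B_R}}|\nabla u|$ and fix $\mu\in(\gamma-1,1)$. Lemma~\ref{lemgrad}, applied in balls of radius $R$ centered in $\overline{B_R}$, gives $S(R)=o(R^\mu)$ as $R\to+\infty$.

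Assume that $S$ is unbounded. Let $R_k$ be a maximum point of $S(R)/R^\mu$ in $[k,+\infty)$, and set
$$u_k(x):=\frac{u(R_kx)-u(0)}{R_kS(R_k)},\qquad F_k(s):=\frac{F\big(u(0)+R_kS(R_k)s\big)}{S(R_k)^2}.$$
Then $\Delta u_k=F_k'(u_k)$, $F_k\to0$ uniformly, $\max_{\overline{B_1}}|\nabla u_k|=1$, and $|\nabla u_k|\le t^\mu$ in $B_t$ for all $t\ge1$. Apply Lemma~\ref{lemharm} to $t^{-1-\mu}u_k(t\,\cdot)$ for $t=2,3,\dots$ A diagonal subsequence of $(u_k)$ converges in $H^1_{loc}(\R^N)$ to a harmonic function $U$ with $|\nabla U|\le t^\mu$ in $B_t$ for $t\ge1$. Since $\mu<1$, the gradient of $U$ is a constant vector, of norm at most $1$. It is not zero, by the last assertion of Lemma~\ref{lemharm}.

Set $\delta:=|\nabla U|^2/5$ and $e:=\nabla U/|\nabla U|$. The excess $E(1,5\delta,e)$ of $u_k$ tends to $0$. By Lemma~\ref{lemiter}, $|\nabla u_k(0)|^2\ge P_k(0)\ge4\delta$ for large $k$. This is impossible, since $|\nabla u_k(0)|=|\nabla u(0)|/S(R_k)\to0$. Thus $\nabla u$ is bounded.

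Assume lastly that $F$ is periodic, that $f$ is Lipschitz-continuous and that $u$ is unbounded. The range of $u$ then contains a minimum point $t_0$ of $F$, and $f(t_0)=0$. If~\eqref{modica} held, we would have $|\nabla u|\le\sqrt{\mathrm{Lip}(f)}\,|u-t_0|$ in $\R^N$, and Gronwall's lemma would give $u\equiv t_0$. Hence~\eqref{modica} fails, and $u$ is one-dimensional by Theorem~\ref{th3}.\hfill$\Box$

\end{document}
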